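\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\uE}{\overline{\mathbb{E}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[Characteristic factors along generalized polynomials]{Characteristic factors for multiple ergodic averages along generalized polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multiple ergodic averages, generalized polynomials, characteristic factors}
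\begin{abstract}
We prove that a Host--Kra factor is characteristic for multiple ergodic averages along generalized polynomials, under a distinctness condition that is also necessary.
The iterates may involve arbitrary real powers, as in $\fl{n^{a}}\fl{n^{b}}$, and for independent iterates the Kronecker factor suffices.
The proof combines a PET induction along a path in a nilpotent group with an equidistribution argument on nilmanifolds that uses an auxiliary variable.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,\mu,T)$ be an invertible measure-preserving system on a Lebesgue probability space, and let $q_1,\dots,q_\ell$ be integer polynomials such that no two of $0,q_1,\dots,q_\ell$ differ by a constant.
By theorems of Host and Kra \cite{HKb} and Leibman \cite{Lb}, the averages
\begin{equation}\label{eq:av}
\frac1N\sum_{n=1}^{N}T^{q_1(n)}f_1\cdots T^{q_\ell(n)}f_\ell,\qquad f_i\in L^\infty(X),
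\end{equation}
tend to zero in $L^2$ if a uniformity seminorm of sufficiently high order vanishes on one of the $f_i$.
Thus a Host--Kra factor is characteristic, and the limit can be computed on nilsystems.
This contains Bergelson's theorem on weakly mixing systems \cite{B} and underlies the optimal recurrence bounds in \cite{FK}.
There are analogues for integer parts of Hardy field functions \cite{F10,Ts}.

Much less is known for \emph{generalized polynomials}, which are built from real polynomials by sums, products and integer parts.
Bergelson and Leibman \cite{BL} proved that \eqref{eq:av} converges for $\ell=1$ and conjectured convergence in general, see also the problem list \cite{F16}.
Norm convergence is the subject of a recent preprint of Liu \cite{Liu}.
We consider the problem of finding the characteristic factors, and hence the limit.
To our knowledge it had been solved only for $\ell=1$ \cite{BL,BHS}, for generalized linear functions \cite{BLS}, and for integer parts of ordinary polynomials \cite{Ts}.
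For weakly mixing systems, Bergelson and McCutcheon \cite{BM} obtained a multiple mixing theorem with limits along idempotent ultrafilters in place of averages.

We solve the problem for a larger class of iterates.
A \emph{bracket sequence} is an element of the smallest ring of real sequences on $\N$ that contains $cn^a$ for all $c,a\in\R$ and is closed under taking integer parts.
Examples are all generalized polynomials, $\fl{n^{3/2}}^2$, and $\fl{\sqrt n\fl{n^\pi}}$.
Put $q_0=0$.
We call integer sequences $q_1,\dots,q_\ell$ \emph{essentially distinct} if every level set of $q_i-q_j$ has density zero for $0\le i<j\le\ell$.

\begin{theorem}\label{thm:main}
Let $q_1,\dots,q_\ell$ be essentially distinct integer-valued bracket sequences.
Then there exists $s\in\N$ such that for every $\epsilon>0$ there is $\eta>0$ with the following property.
For every system and all functions $f_1,\dots,f_\ell$ bounded by $1$ with $\min_i\|f_i\|_{U^s}<\eta$ we have
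\[
\limsup_{N\to\infty}\ \sup_{\|f_0\|_\infty\le1}\ \frac1N\sum_{n=1}^N\Big|\int f_0\,T^{q_1(n)}f_1\cdots T^{q_\ell(n)}f_\ell\,d\mu\Big|\le\epsilon.
\]
In particular, the averages \eqref{eq:av} tend to zero in $L^2$ if $\|f_i\|_{U^s}=0$ for some $i$.
\end{theorem}

The hypothesis cannot be weakened.
Indeed, if $f$ is a coordinate function of the symmetric Bernoulli shift on $\{\pm1\}^\Z$, then $\int T^{q_i(n)}f\cdot T^{q_j(n)+c}f\,d\mu$ is the indicator function of the level set $\{q_i-q_j=c\}$.

A first consequence is convergence.
We claim no priority here in the case of generalized polynomials, but the statement with real powers appears to be new.

\begin{theorem}\label{thm:conv}
The averages \eqref{eq:av} converge in $L^2$ for all integer-valued bracket sequences $q_1,\dots,q_\ell$.
\end{theorem}

Call $q_1,\dots,q_\ell$ \emph{independent} if $\{n:|\sum_i\lambda_iq_i(n)|\le C\}$ has density zero for all $\lambda\in\R^\ell\setminus\{0\}$ and $C>0$.
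This holds for $\fl{n^a},\fl{n^b},\fl{n^a}\fl{n^b}$ if $0<a<b$, and for $n\fl{\alpha_1n},\dots,n\fl{\alpha_\ell n}$ if $1,\alpha_1,\dots,\alpha_\ell$ are rationally independent.

\begin{theorem}\label{thm:kron}
Let $q_1,\dots,q_\ell$ be independent integer-valued bracket sequences and let $f_0,\dots,f_\ell\in L^\infty(X)$, where $\|f_i\|_{U^2}=0$ for some $i\ge1$.
Then $\int\prod_{j=0}^\ell T^{q_j(n)}f_j\,d\mu$ tends to zero in density, and the averages \eqref{eq:av} tend to zero in $L^2$.
\end{theorem}

The obstacle to lowering the order from $s$ to $2$ is that bracket sequences satisfy many nonlinear identities, such as $2\sqrt2n\fl{\sqrt2n}\equiv-\{\sqrt2n\}^2\pmod 1$, and these cause resonances between orbits on nilmanifolds.
We remove them by the idea that Frantzikinakis and Zorin-Kranich \cite{FZ} used for non-commuting transformations.
If an auxiliary variable shifts all the orbits at once, then the leading term in that variable depends only \emph{linearly} on the iterates.
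Proposition~\ref{prop:slab} gives this principle in a form that applies to arbitrary sequences.

The sequences are \emph{jointly ergodic} for a system if \eqref{eq:av} always converges to $\prod_i\int f_i\,d\mu$.
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$.

\begin{corollary}\label{cor:je}
Integer-valued bracket sequences $q_1,\dots,q_\ell$ are jointly ergodic
\begin{enumerate}
\item for all weakly mixing systems if and only if they are essentially distinct, and
\item for all totally ergodic systems if and only if $\frac1N\sum_{n\le N}e(\sum_i\theta_iq_i(n))\to0$ whenever $\theta_1,\dots,\theta_\ell$ generate a non-trivial torsion-free subgroup of $\T$.
\end{enumerate}
\end{corollary}

We also obtain multiple recurrence with the optimal lower bound.

\begin{corollary}\label{cor:rec}
Let $q_1,\dots,q_\ell$ be independent integer-valued bracket sequences.
Suppose that for every finite $\Theta\subset\R$ and $\delta>0$ the set of $n$ with $\|\theta q_i(n)\|<\delta$ for all $\theta\in\Theta$ and all $i$ has positive lower density.
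Then for every ergodic system, measurable set $A$, and $\epsilon>0$, the set of $n$ with
\[
\mu(A\cap T^{-q_1(n)}A\cap\dots\cap T^{-q_\ell(n)}A)>\mu(A)^{\ell+1}-\epsilon
\]
has positive lower density.
The same holds for sets $A\subset\Z$, with the shift in place of $T$ and upper Banach density in place of $\mu$.
\end{corollary}

Rotations show that the Diophantine assumption is necessary.
We do not determine the least $s$ in Theorem~\ref{thm:main}, nor do we treat several commuting transformations.

\section{A representation of bracket sequences}
Let $\A$ be the ring of real linear combinations of the functions $t^a$, $a\in\R$.
An element of $\A$ that is $O(\log t)$ has no positive exponents, so it is bounded on $[1,\infty)$ and converges at infinity.

Unless stated otherwise, $G$ is a connected, simply connected nilpotent Lie group and $\Gamma\le G$ is a lattice.
Polynomials and semialgebraic sets on $G$ are defined in exponential coordinates.
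A polynomial is \emph{integral} if it maps $\Gamma$ to $\Z$.
The group acts on polynomials on the right by $P^x(y)=P(xy)$.
Given finitely many integral polynomials, their translates and the constants span a finite-dimensional space $W$ on which $G$ acts unipotently.
Since $\Gamma$ is Zariski dense, the integral elements of $W$ form a $\Gamma$-invariant lattice.

A \emph{curve} is a map $g:(0,\infty)\to G$ with coordinates in $\A$.
Curves form a group, and the \emph{velocity} $g'g^{-1}$ of a curve also has coordinates in $\A$.
Boundedness always refers to $t\ge1$.

A \emph{model} consists of $G$, $\Gamma$, a curve $g$ with bounded velocity, and a bounded semialgebraic fundamental domain $D$ for $G/\Gamma$.
We write
\[
g(n)=x_n\gamma_n,\qquad x_n\in D,\quad\gamma_n\in\Gamma.
\]
A subset of $\N$ is \emph{definable} if it is a finite Boolean combination of sets $\{n:\sum_ka_k(n)Q_k(x_n)>0\}$, where the sums are finite, $a_k\in\A$, and the $Q_k$ are polynomials.

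The next lemma is a variant of the representation theorem in \cite{BL}.
The bound on the velocity is what will make PET induction possible.

\begin{lemma}\label{lem:model}
Given finitely many bracket sequences, there is a model in which each of them is a finite sum of terms $1_E(n)a(n)P(\gamma_n)$ with $E$ definable, $a\in\A$, and $P$ integral.
For integer-valued sequences one can take $a=1$ in all terms.
\end{lemma}
\begin{proof}
In any model these sums form a ring containing $\A$.
Starting from the trivial group, it suffices to show the following.
For each such sum $u$, the model can be extended so that $\fl u$ is such a sum with $a=1$ in all terms.
An extension is required to project onto the original model, including the points $x_n$ and $\gamma_n$.

Consider first a term $a(n)P(\gamma_n)$ with $P\neq0$.
Choose a basis $\mathbf p=(P_1,\dots,P_d)$ of the lattice of integral polynomials in the space $W$ generated by $P$.
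Absorbing an integer factor into $a$, we may assume $P=P_1$.
We have $\mathbf p(xy)=\pi(x)\mathbf p(y)$ for a unipotent representation $\pi$ with $\pi(\Gamma)\subset GL_d(\Z)$.

Let $U$ be the space of real polynomials in $z$ of degree at most $J$, with the monomial basis, and let $\tau_t$ be the substitution $z\mapsto z+t$.
The group $G\times\R$ acts on $V=\R^d\otimes U$ by $\pi\otimes\tau$, and $\Gamma\times\Z$ preserves the coordinate lattice $V_\Z$.
Define
\[
\tilde G=V\rtimes(G\times\R),\quad
\tilde\Gamma=V_\Z\rtimes(\Gamma\times\Z),\quad
\tilde D=(D\times[0,1))\cdot[0,1)^{\dim V}.
\]
Then $\tilde G$ is nilpotent and $\tilde D$ is a fundamental domain.
Let $a_t(z)=\sum_{j\le J}a^{(j)}(t)(z-t)^j/j!$ and
\[
\tilde g(t)=(g(t),t)\cdot\big(\mathbf p(1_G)\otimes a_t\big).
\]
Since $\partial_ta_t=a^{(J+1)}(t)(z-t)^J/J!$, the velocity of $\tilde g$ is the velocity of $(g(t),t)$ plus
\[
\mathbf p(g(t))\otimes a^{(J+1)}(t)z^J/J!.
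\]
This is bounded if $J$ is large.
With $w_n=\mathbf p(\gamma_n)\otimes\tau_na_n$ we have
\[
\tilde g(n)=\big((x_n,0)\cdot\{w_n\}\big)\cdot\big(\fl{w_n}\cdot(\gamma_n,n)\big),
\]
where integer and fractional parts are taken coordinatewise.
The first factor lies in $\tilde D$ and the second in $\tilde\Gamma$.
One coordinate of $w_n$ is $a(n)P(\gamma_n)$.
Its integer part is therefore an integral polynomial in $\tilde\gamma_n$, and its fractional part is a polynomial in $\tilde x_n$.

Now let $u=\sum_k1_{E_k}u_k$ with $u_k(n)=a_k(n)P_k(\gamma_n)$, and make this extension for each $k$ in turn.
Then
\[
\fl u=\sum_k1_{E_k}\fl{u_k}+\Big\lfloor\sum_k1_{E_k}\{u_k\}\Big\rfloor,
\]
and the last term takes finitely many values, each on a definable set.
\end{proof}

\section{Equidistribution results on nilmanifolds}
We denote averages over finite sets by $\E$ and put $\uE_n=\limsup_{N\to\infty}\E_{n\le N}$.
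A \emph{horizontal character} is a continuous homomorphism $\chi:G\to\R$ with $\chi(\Gamma)\subset\Z$.
We use the following form of a theorem of Green and Tao.

\begin{theorem}[{\cite[Theorem 2.9]{GT}}]\label{thm:GT}
For $F\in C(G/\Gamma)$, $\epsilon>0$, and $J\in\N$ there are a constant $C$ and a finite set of non-trivial horizontal characters with the following property.
Suppose that $\log p:\Z\to\operatorname{Lie}(G)$ is a polynomial of degree at most $J$ and $|\E_{h\le H}F(p(h)\Gamma)-\int F|>\epsilon$.
Then one of these characters satisfies $\chi(p(h))=\sum_k\alpha_k\binom hk$ with $\|\alpha_k\|\le CH^{-k}$ for all $k\ge1$.
\end{theorem}

It applies to curves by Taylor expansion, as in \cite{F09}; compare also \cite{R}.
Call a curve $g$ \emph{irrational} if there is no non-trivial horizontal character $\chi$ for which $\chi\circ g$ is the sum of a bounded function and an element of $\Q[t]$.
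This depends only on the commensurability class of $\Gamma$.

\begin{lemma}\label{lem:equid}
If $g$ is irrational, then $g(n)\Gamma$ is equidistributed in $G/\Gamma$ along every infinite arithmetic progression.
\end{lemma}
\begin{proof}
Let $r$ be the step of the progression and let $j\in\N$ exceed all exponents in $\log g$.
Choose $0<\rho<1$ such that $j\rho$ is smaller than all positive exponents, and put $H=\fl{N^{1-\rho}}$.
Let $\log p_N(h)$ be the Taylor polynomial of degree $J\ge j$ of $h\mapsto\log g(N+rh)$.
For $0\le h\le H$ the error is $O(N^{j-\rho(J+1)})$.
The group law is polynomial, so for large $J$ we have $g(N+rh)p_N(h)^{-1}\to1_G$ uniformly in this range.

If the lemma fails, then Theorem~\ref{thm:GT} applies to $p_N$ for some $F,\epsilon$ and infinitely many $N$.
Pass to a subsequence on which the character is fixed, and multiply it by $J!$ to pass to the monomial basis.
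We obtain $\chi\ne0$ such that $\phi=\chi\circ g$ satisfies
\begin{equation}\label{eq:major}
\|r^k\phi^{(k)}(N)/k!\|\ll H^{-k},\qquad1\le k\le J.
\end{equation}
Suppose that $\phi$ has a positive non-integer exponent, and let $a$ be the largest one.
Then $|\phi^{(j)}(N)|\asymp N^{a-j}\to0$, and \eqref{eq:major} gives $a\le j\rho$, which is false.
Hence $\phi$ is a polynomial plus a bounded element of $\A$.
Let $k\ge1$ be the largest degree in which this polynomial has an irrational coefficient, say $\alpha$.
Then $r^k\phi^{(k)}(N)/k!$ is the sum of $r^k\alpha$, a rational with bounded denominator, and $o(1)$.
This contradicts \eqref{eq:major} as well.
\end{proof}

Any curve can be factorized in the manner of \cite{La,GT}.
A closed connected subgroup $G_0$ is \emph{rational} if $G_0\cap\Gamma$ is a lattice in $G_0$.
An element of $G$ is rational if it has a positive power in $\Gamma$.

\begin{lemma}\label{lem:factor}
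Every curve $g$ has factorizations of the following two kinds, where $b$ is a bounded curve and $g_0$ is a curve in a rational subgroup $G_0$.
\begin{enumerate}
\item $g=bg_0r$, where $g_0$ is irrational in $G_0$, the elements $r(n)$ are rational, and $r(n)\Gamma$ is periodic.
\item $g=bg_0$, where $t\mapsto g_0(\theta t)$ is irrational in $G_0$ for some $0<\theta<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\chi\ne0$ and $\chi\circ g=c+p$ with $c\in\A$ bounded and $p\in\Q[t]$.
Choose a rational element $\exp\zeta$ with $\chi(\exp\zeta)=1$.
Then $\exp(-c\zeta)\,g\exp(-p\zeta)$ is a curve in the rational subgroup $\ker\chi$.
Iterating gives (1), because rational polynomial sequences are periodic modulo $\Gamma$ \cite[Appendix A]{GT}.

For (2), make this reduction only when $p=0$.
When the process stops, $\chi\circ g_0$ has a positive exponent for every non-trivial horizontal character $\chi$ of $G_0$.
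Each of these countably many characters excludes at most countably many $\theta$.
\end{proof}

The first factorization describes the distribution of a bracket sequence.
For generalized polynomials this is due to \cite{BL}.

\begin{corollary}\label{cor:mean}
For every bracket sequence $u$ there is $C$ such that $\{n:C<|u(n)|\le R\}$ has density zero for all $R$.
If $u$ is bounded, then $\lim_N\E_{n\le N}u(n)$ exists.
\end{corollary}
\begin{proof}
Apply Lemmas~\ref{lem:model} and~\ref{lem:factor}(1), and restrict to a residue class on which $r(n)\Gamma=r_0\Gamma$.
By Lemma~\ref{lem:equid} for the lattice $G_0\cap r_0\Gamma r_0^{-1}$, we have $g(n)\Gamma=b(n)y_nr_0\Gamma$, where $y_n$ is equidistributed in a bounded semialgebraic fundamental domain in $G_0$.
Thus $x_n=b(n)y_nr_0\delta_n$, where $\delta_n$ ranges over a finite subset of $\Gamma$ and is determined by the condition $x_n\in D$.

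Call a sequence \emph{elementary} if it is zero or a finite sum $\sum_kQ_k(y_n)n^{a_k}$ with non-zero polynomials $Q_k$ on $G_0$ and $a_1>a_2>\cdots$.
Since $D$ is semialgebraic, the signs of finitely many elementary sequences determine $\delta_n$ and membership in the relevant definable sets.
As $\gamma_n=x_n^{-1}g(n)$, they also determine an elementary formula for $u(n)$.

The zero set of $Q_1$ is closed and null.
Hence a non-zero elementary sequence has the sign of $Q_1(y_n)$ outside a set of density zero.
If $a_1>0$, its modulus tends to infinity in density.
If $a_1\le0$, it equals $Q(y_n)+o(1)$ for a polynomial $Q$.
So, up to density zero, the residue class splits into finitely many sets $\{n:y_n\in S\}$ with $S$ semialgebraic, and on each of them $u$ behaves in one of these two ways.
Both claims follow.
\end{proof}

The second factorization gives the form in which the iterates enter the seminorm estimate.

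\begin{corollary}\label{cor:normal}
Let $q_1,\dots,q_\ell$ be integer-valued bracket sequences.
There are a model in which $g(n)\Gamma$ is equidistributed, a number $0<\theta<1$, and finitely many $\ell$-tuples $\bP$ of integral polynomials, such that for every $n$ one of these tuples satisfies
\[
(q_1(n),\dots,q_\ell(n))=\bP(\gamma_{\lceil n/\theta\rceil}).
\]
\end{corollary}
\begin{proof}
Apply Lemmas~\ref{lem:model} and~\ref{lem:factor}(2).
The curve $g_0=b^{-1}g$ has bounded velocity.
The new model is $G_0$ with the lattice $G_0\cap\Gamma$ and the curve $g_0(\theta t)$, which is equidistributed by Lemma~\ref{lem:equid}.
Write $g_0(\theta k)=y_k\gamma'_k$ in this model.
For $k=\lceil n/\theta\rceil$ the element
\[
\delta=\gamma_n(\gamma'_k)^{-1}=x_n^{-1}b(n)\,g_0(n)g_0(\theta k)^{-1}\,y_k
\]
of $\Gamma$ is bounded, so it takes finitely many values.
It remains to note that $P(\gamma_n)=P^\delta(\gamma_k')$.
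\end{proof}

Our last result in this section concerns the system rather than the iterates.
In an ergodic nilsystem, with $k_0=0$ and continuous $f_i$, unique ergodicity gives
\begin{equation}\label{eq:corr}
c(\bk):=\int\prod_{i=0}^\ell T^{k_i}f_i\,d\mu=\lim_{M\to\infty}\E_{m\le M}\prod_{i=0}^\ell f_i(T^{m+k_i}x)
\end{equation}
for every $x$.
For characters of a unipotent affine system the right-hand side is an exponential sum in $m$.
The highest coefficient that depends on $\bk$ is affine in $\bk$, and this is the observation behind \cite[Proposition 2.4]{FZ}.
The reduction to affine systems used there requires polynomial iterates.
We avoid it by letting the auxiliary variable run along a one-parameter subgroup, where the linear dependence comes from a commutator, as in the spectral theory of nilsystems \cite{P}.

A \emph{slab} is a set $\{\bk\in\Z^\ell:|\lambda\cdot\bk|\le C\}$ with $\lambda\in\R^\ell\setminus\{0\}$.

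\begin{proposition}\label{prop:slab}
Let $(X,\mu,T)$ be an ergodic nilsystem and suppose that one of $f_0,\dots,f_\ell\in L^\infty(X)$ is orthogonal to the Kronecker factor.
Then for every $\epsilon>0$ the integral in \eqref{eq:corr} satisfies $|c(\bk)|\le\epsilon$ outside finitely many slabs.
\end{proposition}
\begin{proof}
Write $X=G/\Gamma$ and $Tx=ax$, where now $G$ may be disconnected.
We may assume that $G$ is generated by $a$ and its identity component $G^o$.
Then the terms $G_j$ of the lower central series are connected for $j\ge2$, and $\Gamma\cap G_j$ is cocompact in $G_j$, see \cite[Chapters 10 and 11]{HKc}.

We use induction on the step $s$.
For $s=1$ one of the functions is zero.
For $s\ge2$ it suffices to compare $c$ with the correlation of the conditional expectations onto $G/G_s\Gamma$.
By approximation and Fourier expansion along $G_s/(\Gamma\cap G_s)$, we only have to bound $c$ for continuous functions with
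\[
f_i(zx)=\psi_i(z)f_i(x),\qquad z\in G_s,
\]
where the $\psi_i$ are characters of this torus, not all trivial.
If $\prod_i\psi_i\neq1$, then $c=0$.
So we may assume that $\psi=\psi_{i_0}$ is non-trivial for some $i_0\ge1$.

The commutator map $G\times G_{s-1}\to G_s$ is a homomorphism in each variable.
We claim that $\psi([a,\cdot])$ is non-trivial on $G_{s-1}^o$.
Otherwise it is trivial on $G_{s-1}$, since this group is connected or generated by $G^o$ and $a$.
For $\gamma\in\Gamma\cap G_{s-1}$ the continuous function $x\Gamma\mapsto\psi([x,\gamma])$ is then $T$-invariant, hence equal to $1$.
Thus $\psi([x,\cdot])$ lies in the discrete group of characters of $G_{s-1}$ that are trivial on $\Gamma\cap G_{s-1}$.
It is therefore trivial for $x\in G^o$, and by assumption also for $x=a$.
This forces $\psi=1$, and the claim follows.

Choose a one-parameter subgroup $(u_m)_{m\in\R}$ of $G_{s-1}$ on which $\psi([a,\cdot])$ is non-trivial.
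Then $\psi_i([a,u_m])=e(m\lambda_i)$ with $\lambda=(\lambda_1,\dots,\lambda_\ell)\ne0$.
Substituting $u_mx$ for $x$ and using $a^ku_m=u_ma^k[a,u_m]^k$, we get
\[
c(\bk)=e(m\lambda\cdot\bk)\int\prod_{i=0}^\ell f_i(u_ma^{k_i}x)\,d\mu(x).
\]
As $m\to0$, the last integral is $c(\bk)+o(1)$ uniformly in $\bk$.
Taking $m=1/(2\lambda\cdot\bk)$ shows that $c(\bk)\to0$ as $|\lambda\cdot\bk|\to\infty$.
\end{proof}

\section{A seminorm estimate}
In this section all functions are real-valued and bounded by $1$, and systems need not be ergodic.
Let $(X^{[s]},\mu^{[s]},T^{[s]})$ be the cube system of \cite{HKa}, and let $f^{[s]}$ be the $2^s$-fold tensor power of $f$.
The uniformity seminorms are given by $\|f\|_{U^s}^{2^s}=\int f^{[s]}d\mu^{[s]}$.
They are $T$-invariant, increase with $s$, dominate $|\int f\,d\mu|$, and satisfy the Cauchy--Schwarz--Gowers inequality $|\int\bigotimes_\omega f_\omega\,d\mu^{[s]}|\le\prod_\omega\|f_\omega\|_{U^s}$.
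Put $\Delta_kf=f\cdot T^kf$ and $\Delta_\bk=\Delta_{k_1}\cdots\Delta_{k_r}$.
Then
\begin{equation}\label{eq:cube}
\|f\|_{U^{s+r}}^{2^{s+r}}=\|f^{[s]}\|_{U^r(X^{[s]})}^{2^r}=\lim_{H\to\infty}\E_{\bk\in[-H,H]^r}\|\Delta_\bk f\|_{U^s}^{2^s}.
\end{equation}
The first identity follows from the definition.
The second is the convergence of cubic averages \cite{HKa}, applied to the ergodic components of $\mu^{[s]}$.

We need a finitary form of the usual estimate for linear iterates.

\begin{lemma}\label{lem:linear}
For $r\ge0$ and $\epsilon,\sigma,C>0$ there is $\eta>0$ with the following property.
Let $H\in\N$ and $L=\lceil4C+2\rceil$, and let $\kappa_0,\dots,\kappa_r\in[-C,C]$ have mutual distances at least $\sigma$.
Then
\[
\E_{|u|\le H}\Big|\int\prod_{j=0}^rT^{\fl{u\kappa_j}}F_j\,d\mu\Big|\ge\epsilon
\quad\text{implies}\quad
\E_{\bk\in[-LH,LH]^r}\Big|\int\Delta_\bk F_r\,d\mu\Big|\ge\eta.
\]
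\end{lemma}
\begin{proof}
The case $r=0$ is trivial.
For $r\ge1$, compose with $T^{-\fl{u\kappa_0}}$ and remove $F_0$ by the Cauchy--Schwarz inequality.
This gives
\[
\E_{|u|,|u'|\le H}\Big|\int\prod_{j=1}^rT^{\fl{u\kappa_j}}\Delta_{k_j}F_j\,d\mu\Big|\ge\epsilon^2,
\]
where $k_j=k_j(u,u')$ differs from $(u'-u)(\kappa_j-\kappa_0)$ by less than $2$.
For each $v=u'-u$ there are at most $4^r$ possible tuples $(k_j)$.
Hence for $\gg_r\epsilon^2H$ values of $v$ there is a tuple for which the average over $u$ is $\gg_r\epsilon^2$.
We have $|k_r|\le LH$, and each $k_r$ arises from $O_\sigma(1)$ values of $v$.
Now apply the induction hypothesis to the functions $\Delta_{k_j}F_j$ and sum over $k_r$.
\end{proof}

Fix a model in which $g(n)\Gamma$ is equidistributed.
The zero set of a non-zero polynomial $Q$ on $G$ is closed and null, so
\begin{equation}\label{eq:generic}
\lim_{\sigma\to0}\uE_n1_{\{|Q(x_n)|\le\sigma\}}=0.
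\end{equation}
Write $P\equiv P'$ if $P-P'$ is constant, and likewise for tuples.
A \emph{family} is a tuple $\bP=(P_1,\dots,P_\ell)$, $\ell\ge0$, of integral polynomials such that no two of $0,P_1,\dots,P_\ell$ are congruent.
Set
\[
\Lambda_\bP(f_0,\dots,f_\ell)=\limsup_{N\to\infty}\E_{n\le N}\Big|\int f_0\prod_{i=1}^\ell T^{P_i(\gamma_n)}f_i\,d\mu\Big|,
\]
where $f_0$, but no other function, may depend on $N$.

\begin{proposition}\label{prop:pet}
For every family $\bP$ there is $s$ such that for every $\epsilon>0$ there is $\eta>0$ with the following property.
In any system, $\Lambda_\bP(f_0,\dots,f_\ell)\ge\epsilon$ implies $\|f_i\|_{U^s}\ge\eta$ for all $i\ge1$, and also for $i=0$ if $f_0$ does not depend on $N$.
\end{proposition}
\begin{proof}
We use the PET ordering of \cite{B}.
Fix an invariant space $W$ containing the family, with a flag $\R=W_0\subset\dots\subset W_d=W$ such that $P^x-P\in W_{j-1}$ for $P\in W_j$ and $x\in G$.
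An element of $W_j\setminus W_{j-1}$ has \emph{degree} $j$, and its \emph{leading term} is its class modulo $W_{j-1}$.
The \emph{weight} of a family in $W$ is $(w_d,\dots,w_1)$, where $w_j$ counts the distinct leading terms of degree $j$.

Deleting members does not increase the weight in the lexicographic order.
If $P_*$ is a member of least degree and $\delta\in\Gamma$, then every family formed from the polynomials $P_i-P_*$ and $P_i^\delta-P_*$ has smaller weight.

We use lexicographic induction on $(w_d,\dots,w_1,\ell)$ and show that $s$ depends only on this vector.
The case $\ell=0$ is trivial.
Let $\ell\ge1$ and $\epsilon\le1$.
Only finitely many vectors belong to families with at most $2\ell$ members, so a single order $s'$ serves for all such families that precede $\bP$.
In Steps 1--3 we prove the weaker assertion
\begin{equation}\label{eq:weak}
\Lambda_\bP(f_0,\dots,f_\ell)\ge\epsilon\quad\Longrightarrow\quad\max_{i\ge1}\|f_i\|_{U^{s_1}}\ge\eta_1(\epsilon),
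\end{equation}
where $s_1=s'+\ell$ and $\eta_1(\epsilon)>0$ does not depend on the system.
Put $F_n=\prod_{i\ge1}T^{P_i(\gamma_n)}f_i$.

\medskip\noindent\emph{Step 1: the time scale.}
Let $W'$ be spanned by the constants and the translates of the $P_i$.
We write operators on $W'$ on the right, so that $Px=P^x$.
The velocity of $g$ acts on $W'$ by a bounded matrix $V(t)$ with entries in $\A$.

We claim that $V(t)$ is not $O(1/t)$.
Among $P_1$ and its iterated differences along $\Gamma$, choose a non-constant $Q$ of least degree.
Then $Q^x-Q$ is constant for $x\in\Gamma$, hence for all $x\in G$.
So $\chi=Q-Q(1_G)\in W'$ is a non-trivial horizontal character, and $(\chi\circ g)'(t)=\chi V(t)$.
If $V(t)=O(1/t)$, then $\chi\circ g$ is $O(\log t)$ and therefore converges, contrary to equidistribution.

It follows that
\[
V(t)=t^{-\beta}(\Xi+o(1)),\qquad0\le\beta<1,\quad\Xi\ne0.
\]
The operator $\Xi$ lowers degrees and annihilates constants.
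Hence $\bQ(x)=\bP x^{-1}\Xi$ is a polynomial map from $G$ to $(W')^\ell$ that is not identically zero.

Given $H\in\N$, partition $\N$ into consecutive intervals $I$ of length $H\lceil n_I^\beta\rceil$, where $n_I=\min I$.
Let $I(n)$ be the interval containing $n$, so that $|I(n)|=o(n)$.
For $n,n'\in I$ put $h=(n-n')/n_I^\beta\in[-2H,2H]$.
After rescaling time by $n_I^\beta$, the differential equation for $g$ shows that $g(n)g(n')^{-1}$ acts on $W'$ as $e^{h\Xi}+o(1)$.
Therefore
\begin{equation}\label{eq:shift}
\bP_{n,n'}:=\bP\gamma_n\gamma_{n'}^{-1}=\bP x_n^{-1}e^{h\Xi}x_{n'}+o(1)
\end{equation}
as $n\to\infty$ with $H$ fixed.
These tuples are integral and bounded, so for each $H$ there are only finitely many of them.
Note that $\bP_{n,n'}(\gamma_{n'})=\bP(\gamma_n)$.

Write $n\sim n'$ if $n,n'$ lie in the same interval and $\bP_{n,n'}\equiv\bP$.
The last condition means $\bP\gamma_n\equiv\bP\gamma_{n'}$, so this is an equivalence relation.
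In the next two steps $n$ is large in terms of $H$, and implied constants depend neither on $H$ nor on the system.

\medskip\noindent\emph{Step 2: the nonlinear case.}
Suppose that $\bQ(x)\not\equiv0$ for some $x$.
By \eqref{eq:generic} there is $\sigma>0$ such that $\bQ(x_n)$ has norm at least $\sigma$ modulo constants, except on a set of upper density at most $\epsilon^2/4$.
Fix $n$ outside this set.

Modulo constants, $h\mapsto\bP x_n^{-1}e^{h\Xi}$ is a polynomial of degree at most $d$ with linear coefficient $\bQ(x_n)$.
By \eqref{eq:shift} it is $O(1)$ at every $h$ arising from some $n'\sim n$.
Suppose that at least $\epsilon^2|I(n)|/4$ integers $n'$ satisfy $n'\sim n$.
For large $H$ we could then select $d+1$ such values of $h$ with gaps $\gg\epsilon^2H$, and Lagrange interpolation would give $\sigma=O_\epsilon(1/H)$.
Fix $H$, depending only on $\bP$ and $\epsilon$, so large that this is impossible.
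Then $\uE_n\E_{n'\in I(n)}1_{\{n\sim n'\}}\le\epsilon^2/2$.

The Cauchy--Schwarz inequality on each interval removes $f_0$ and gives
\[
\epsilon^2\le\uE_n\E_{n'\in I(n)}\Big|\int F_nF_{n'}\,d\mu\Big|.
\]
Let $M$ be the number of values of $\bP_{n,n'}$.
One of them, say $\bP^\delta\not\equiv\bP$, must satisfy
\begin{equation}\label{eq:doubled}
\uE_n\Big|\int\prod_{i=1}^\ell T^{P_i(\gamma_n)}f_i\cdot T^{P_i^\delta(\gamma_n)}f_i\,d\mu\Big|\ge\frac{\epsilon^2}{2M}.
\end{equation}
A unipotent operator that permutes a finite set fixes it pointwise.
So the $\ell$-element sets $\{P_i\}$ and $\{P_i^\delta\}$ differ modulo constants, and some $P_j$ is congruent to none of the other $2\ell-1$ polynomials.
In \eqref{eq:doubled}, combine the factors whose polynomials are congruent and compose with $T^{-P_*(\gamma_n)}$.
We obtain a family of smaller weight.
None of its functions depends on $N$, and one of them is $f_j$.
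The induction hypothesis bounds $\|f_j\|_{U^{s'}}$ from below.
At most $M$ families can occur, so \eqref{eq:weak} follows.

\medskip\noindent\emph{Step 3: the linear case.}
Now suppose that $\bQ(x)=(\kappa_1(x),\dots,\kappa_\ell(x))$ consists of constants for every $x$.
The $\kappa_i$ are polynomials in $x$, not all zero.
Put $\kappa_0=0$.
Formula \eqref{eq:shift} becomes
\[
\bP_{n,n'}=\bP x_n^{-1}x_{n'}+h\bQ(x_n)+o(1).
\]
Modulo constants this is $O(1)$.
Hence every sufficiently distant interval contains at most $C=O(1)$ equivalence classes, and
\begin{equation}\label{eq:linear}
P_i(\gamma_{n'})=P_i(\gamma_n)-h\kappa_i(x_n)+O(1)\qquad\text{if }n'\sim n.
\end{equation}

Call $n\le N$ \emph{heavy} if $|\int f_0F_n\,d\mu|\ge\epsilon/2$.
For infinitely many $N$ there are at least $\epsilon N/3$ heavy integers.
By \eqref{eq:generic} there is $\sigma>0$, independent of $H$, such that the distinct polynomials among $\kappa_0,\dots,\kappa_\ell$ take $\sigma$-separated values at $x_n$, except on a set of upper density at most $\epsilon/10$.
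Discard that set, and discard every class in an interval $I$ that has fewer than $\epsilon|I|/(10C)$ heavy elements.
For infinitely many $N$, at least $\epsilon N/10$ large heavy integers remain.

Let $n$ be one of them.
Each value of $u=\fl{-h}$ arises from at most $|I(n)|/H$ integers $n'$.
By \eqref{eq:linear} and the pigeonhole principle there are integers $b_i=O(1)$ with
\[
\E_{|u|\le2H}\Big|\int f_0\prod_{i=1}^\ell T^{\fl{u\kappa_i(x_n)}+P_i(\gamma_n)+b_i}f_i\,d\mu\Big|\gg\epsilon^2.
\]
Group the indices $0,\dots,\ell$ according to the polynomial $\kappa_i$.
There are $r+1$ groups, where $1\le r\le\ell$.
Fix a group $S$ that does not contain $0$, and apply Lemma~\ref{lem:linear} with $\prod_{i\in S}T^{P_i(\gamma_n)+b_i}f_i$ as the last function.
Averaging over $n$, we obtain $L=O(1)$ such that
\[
\sum_{(b_i)}\E_{\bk\in[-LH,LH]^r}\uE_n\Big|\int\prod_{i\in S}T^{P_i(\gamma_n)}\big(T^{b_i}\Delta_\bk f_i\big)\,d\mu\Big|\gg_\epsilon1,
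\]
where the sum has $O(1)$ terms.

Subtracting a member of least degree from $(P_i)_{i\in S}$ gives a family that precedes $\bP$ and depends on neither $\bk$ nor $H$.
By the induction hypothesis, for $i\in S$ we have $\|\Delta_\bk f_i\|_{U^{s'}}\gg_\epsilon1$ for a proportion $\gg_\epsilon1$ of all $\bk\in[-LH,LH]^r$.
Letting $H\to\infty$ and using \eqref{eq:cube}, we get $\|f_i\|_{U^{s'+r}}\gg_\epsilon1$.
This completes the proof of \eqref{eq:weak}.

\medskip\noindent\emph{Step 4: passing to a prescribed function.}
We use the device of replacing functions by dual functions, see \cite{PP,F23}.
Fix an index $i$ as in the statement and put $\eta_1=\eta_1(\epsilon^{2^\ell})$.
We go through the indices $k\in\{1,\dots,\ell\}\setminus\{i\}$ in turn, leaving $f_0$ and $f_i$ unchanged.

Suppose that the current functions satisfy $\Lambda_\bP\ge\epsilon'$, and let $R_{N,n}=f_0\prod_{j\ne0,k}T^{P_j(\gamma_n)}f_j$.
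There are signs $\omega_{N,n}$ such that, along a subsequence,
\[
\phi_N=\E_{n\le N}\,\omega_{N,n}T^{-P_k(\gamma_n)}R_{N,n}
\]
converges weakly to a function $\phi$ with $\int f_k\phi\,d\mu\ge\epsilon'$.
Then $|\phi|\le1$ and $\lim\int\phi\phi_N\,d\mu=\int\phi^2d\mu\ge\epsilon'^2$.
So replacing $f_k$ by $\phi$ leaves $\Lambda_\bP\ge\epsilon'^2$.
If $\|\phi\|_{U^{s_1}}<\eta_1$, we make this replacement and move to the next index.
If this happens for every $k$, then \eqref{eq:weak} forces $i\ge1$ and $\|f_i\|_{U^{s_1}}\ge\eta_1$.

Otherwise $\|\phi\|_{U^{s_1}}\ge\eta_1$ at some stage.
By weak convergence and the Cauchy--Schwarz--Gowers inequality,
\[
\|\phi\|_{U^{s_1}}^{2^{s_1}}=\lim\int\phi_N\otimes\phi\otimes\dots\otimes\phi\,d\mu^{[s_1]}\le\|\phi\|_{U^{s_1}}^{2^{s_1}-1}\limsup\|\phi_N\|_{U^{s_1}}.
\]
The triangle inequality and H\"older's inequality now give
\[
\limsup_{N\to\infty}\E_{n\le N}\int R_{N,n}^{[s_1]}\,d\mu^{[s_1]}\ge\eta_1^{2^{s_1}}.
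\]
The left-hand side is the quantity $\Lambda$ for the family with $P_k$ deleted, the system $X^{[s_1]}$, and the functions $f_j^{[s_1]}$.
The induction hypothesis bounds $\|f_i^{[s_1]}\|_{U^{s'}}$ from below.
By \eqref{eq:cube} the proposition holds with $s=s_1+s'$.
\end{proof}

\section{Characteristic factors and proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove slightly more.
Let $E\subset\N$, and assume only that the level sets of each $q_i-q_j$ meet $E$ in sets of density zero.
We show that the estimate holds with $1_E(n)$ inserted in the sum.
Splitting into real and imaginary parts, we may take all functions real.

Apply Corollary~\ref{cor:normal}.
By assumption, the tuples $\bP$ that are not families occur only for a density zero set of $n\in E$.
The map $n\mapsto\lceil n/\theta\rceil$ is injective, so the expression to be estimated is at most
\[
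\theta^{-1}\sum_\bP\sup_{f_0}\Lambda_\bP(f_0,\dots,f_\ell).
\]
Here the sum runs over finitely many families and $f_0$ may depend on $N$.
Proposition~\ref{prop:pet} gives the estimate.
For the last assertion, take $f_0$ to be the complex conjugate of the $N$th average.
\end{proof}

The remaining proofs use the structure theorem of Host and Kra.

\begin{theorem}[{\cite{HKa}}]\label{thm:HK}
For $s\ge2$, every ergodic system has a factor $\mathcal Z_{s-1}$ that is an inverse limit of ergodic $(s-1)$-step nilsystems, such that $\|f\|_{U^s}=0$ if and only if $\E(f|\mathcal Z_{s-1})=0$.
The factor $\mathcal Z_1$ is the Kronecker factor.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
By Corollary~\ref{cor:mean}, only finitely many level sets of each $q_i-q_j$ have positive upper density.
Their indicator functions are bracket sequences, since $1_{\{q=c\}}=\fl{1-\{\sqrt2(q-c)\}}$ for integers $q,c$.
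We can therefore partition $\N$ into finitely many sets $E$ such that $1_E$ is a bracket sequence and each $q_i-q_j$ is either constant on $E$ or has only density zero level sets in $E$.
It suffices to treat the averages weighted by one $1_E$.
Combining factors whose iterates differ by a constant, and pulling out those with constant iterates, we are in the situation of the preceding proof.

By ergodic decomposition and dominated convergence we may assume that the system is ergodic.
By the preceding proof, Theorem~\ref{thm:HK}, and approximation, we may assume that it is a nilsystem and that the $f_i$ are real and continuous.
The Mal'cev coordinates of $T^kx$ are bounded generalized polynomials in $k$ \cite{BL}.
By the Weierstrass theorem, $k\mapsto f_i(T^kx)$ is a uniform limit of bounded generalized polynomials.
Hence $1_E(n)\prod_if_i(T^{q_i(n)}x)$ is a uniform limit of bounded bracket sequences.
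Its averages converge for every $x$ by Corollary~\ref{cor:mean}, and therefore in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kron}]
The seminorm of $f_i$ vanishes on almost every ergodic component, so we may assume ergodicity.
Independent sequences are essentially distinct.
By Theorems~\ref{thm:main} and~\ref{thm:HK} we may replace $f_1,\dots,f_\ell$, and then $f_0$, by their conditional expectations onto $\mathcal Z_{s-1}$.
With an arbitrarily small error, uniform in $n$, we may project further onto a nilsystem factor.
The projection of $f_i$ is still orthogonal to all eigenfunctions.

By Proposition~\ref{prop:slab}, the correlation is at most $\epsilon$ in modulus unless $(q_1(n),\dots,q_\ell(n))$ lies in one of finitely many slabs.
By independence this happens with density zero, which proves the first assertion.
Consequently \eqref{eq:av} tends to zero weakly, and by Theorem~\ref{thm:conv} also in norm.
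\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:je}]
In a weakly mixing system $\|f\|_{U^s}=|\int f\,d\mu|$.
So (1) follows from Theorem~\ref{thm:main} and the example after it.

In (2), necessity follows by testing on characters for an ergodic rotation of a torus.
For sufficiency we first check independence.
Let $\lambda\in\R^\ell\setminus\{0\}$ and $C>0$.
For all but countably many $t$, the numbers $t\lambda_i$ generate a non-trivial torsion-free subgroup of $\T$.
Choose a Schwartz function $K\ge1_{[-C,C]}$.
By dominated convergence,
\[
\E_{n\le N}K\Big(\sum_i\lambda_iq_i(n)\Big)=\int\hat K(t)\,\E_{n\le N}\,e\Big(\sum_it\lambda_iq_i(n)\Big)dt\to0.
\]
Thus the sequences are independent, and Theorem~\ref{thm:kron} reduces the claim to eigenfunctions.
For these it is the hypothesis, because the eigenvalues of a totally ergodic system form a torsion-free group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
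Let $f=\E(1_A|\mathcal Z_1)$.
By Theorem~\ref{thm:kron}, outside a set of $n$ of density zero the measure of the intersection is within $\epsilon/2$ of $\int f\prod_iT^{q_i(n)}f\,d\mu$.
Approximate $f$ by a finite sum of eigenfunctions.
The hypothesis then gives a set of positive lower density on which $\|T^{q_i(n)}f-f\|_2<\epsilon/(2\ell)$ for all $i$.
On this set the integral exceeds $\int f^{\ell+1}d\mu-\epsilon/2\ge\mu(A)^{\ell+1}-\epsilon/2$.
The statement for subsets of $\Z$ follows from the ergodic form of the correspondence principle \cite[Proposition 3.1]{BHK}.
\end{proof}

\end{document}
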